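\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theo}{Theorem}[section]
\newtheorem{coro}[theo]{Corollary}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}

\def\BC{{\mathbb{C}}}
\def\BR{{\mathbb{R}}}
\def\CD{{\mathcal{D}}}
\def\br{{\mathbf{r}}}
\def\be{{\mathbf{e}}}
\def\I{\sqrt{-1}}
\def\GL{\operatorname{GL}\nolimits}
\def\reg{\operatorname{reg}\nolimits}
\def\gen{\operatorname{gen}\nolimits}
\def\im{\operatorname{im}\nolimits}
\def\re{\operatorname{re}\nolimits}
\def\rk{\operatorname{rk}\nolimits}

\title[Convexity and complex reflection arrangements]
{Convexity and the topology of complex reflection arrangements}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a short proof of Bessis' theorem that the hyperplane complement
of a well-generated complex reflection group is a $K(\pi,1)$ space.
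All groups are treated at once, with no enumeration and no computer.
The main step is a case-free proof of the lattice property behind the
dual braid monoid: when the roots are normalised against a regular
eigenvector, the simple elements become faces of a convex polytope.
\end{abstract}

\maketitle

Let $W\subset\GL(V)$ be a finite complex reflection group, and let
$V^{\reg}$ be the set of vectors fixed by no reflection of $W$.
An irreducible $W$ is \emph{well-generated} if $\dim V$ reflections are
enough to generate it. The same term applies to direct sums of such
groups. The purpose of this article is to give a new proof of:

\begin{theo}[Bessis, \cite{bessis04,bessis15}]
\label{main}
If $W$ is well-generated, then $V^{\reg}$ has a contractible universal
cover.
\end{theo}

The real groups are due to Deligne \cite{deligne}, the monomial groups to
Nakamura \cite{nakamura}, and some further cases to Orlik-Solomon
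\cite{os88}. Bessis' argument, the only one we know which reaches all the
remaining groups, has three main parts. The fibres of the
Lyashko-Looijenga map are matched with factorisations of a Coxeter
element, by comparing two numbers which are computed type by type (see
also \cite{douvropoulos}). The divisors of the Coxeter element are shown
to form a lattice, again type by type, and by computer for $G_{24}$,
$G_{27}$, $G_{29}$, $G_{33}$ and $G_{34}$. Finally, the universal cover
is compared with a flag complex through a semi-algebraic open covering.

We replace the first part by Liouville's theorem, the second by a
convexity argument, and the third by a radial retraction. We use none of
the special cases above, no reduction to groups generated by involutions,
and no information on the types of parabolic subgroups. The
classification enters at one point only, through the observation of
Orlik-Solomon that well-generated groups satisfy a duality between
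degrees and codegrees. If this duality is taken as the hypothesis, the
proof is entirely case-free. It also recovers the following result of
\cite{bessis04}:

\begin{theo}
\label{garside}
If $W$ is well-generated, the braid group $\pi_1(W\backslash V^{\reg})$
is a Garside group.
\end{theo}

\subsection*{General strategy}
The outline is that of Bessis. The monodromy of a family of lines in
$W\backslash V$ produces a finite poset $S\subseteq W$ of \emph{simple
elements}, with greatest element a Coxeter element $c$. The space
$W\backslash V^{\reg}$ is homotopy equivalent to a complex $K$ built from
$S$ (Sections \ref{secLL} and \ref{secK}). Once $S$ is known to be a
lattice, the general theory of Garside groups shows that $K$ is
aspherical. Sections \ref{secsimple} to \ref{seclattice} prove the
lattice property.

\subsection*{The root cone}
Let $h$ be the largest degree of $W$, and let $\rho$ be an eigenvector of
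$c$ for the eigenvalue $\exp(2\I\pi/h)$. We scale each root $\alpha$ so
that $\langle\alpha,\rho\rangle=1$, and consider the convex cone spanned
by the roots of the reflections in $S$. We determine all its faces
(Theorem \ref{cone}). Each simple element gives a face, and the meet of
two simple elements is found by intersecting their faces.

The faces are determined by passing from local to global convexity. Local
convexity comes down to one inequality between two roots (Proposition
\ref{ineq}). That inequality follows from an elementary fact: no element
of $W$ has an eigenvalue with argument strictly between $0$ and $2\pi/h$.

\subsection*{Earlier work}
For groups generated by involutions, $S$ is the poset of generalised
non-crossing partitions, by the Hurwitz transitivity checked in
\cite{bessis15}. We do not need this identification. Case-free proofs of
the lattice property were known for real groups, beginning with
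Brady-Watt \cite{bw08}, whose proof also intersects convex sets spanned
by roots. For non-real groups we know of none; the family $G(e,e,n)$ was
treated in \cite{bc} by means of a planar model.

Several ingredients are borrowed. Labelling the points of the
Lyashko-Looijenga covering by their monodromy goes back to Looijenga
\cite{looijenga} and Bessis. In type $A$, a retraction onto the
polynomials with critical values on a circle is studied by
Dougherty-McCammond \cite{dm}. The form $\chi$ of Section
\ref{secsimple} is the Wall form, whose relation with the divisors of $c$
is explained in \cite{bw02}. Proposition \ref{ineq} is a complex
counterpart of the sign conditions on roots used in \cite{bw08}.
Proposition \ref{localglobal} is a polyhedral variant of theorems of van
Heijenoort \cite{vh} and Rybnikov \cite{rybnikov}, and the cone $O_{\br}$
of Section \ref{seccone} is the order cone of a poset \cite{stanley}. In
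type $A$, our root cone is dual to the cone of expansive motions of a
convex polygon, studied by Rote-Santos-Streinu \cite{rss}.

The results used without proof are the facts of invariant theory listed
in Section \ref{secgroups} and the general statement on Garside groups
recalled as Theorem \ref{cmw}.

\section*{Notations}

We write $\re$ and $\im$ for real and imaginary parts. The space $V$
carries a $W$-invariant Hermitian product $\langle\cdot,\cdot\rangle$,
linear in the first variable. A \emph{root} of a reflection is a non-zero
vector orthogonal to its hyperplane. A \emph{Hurwitz move} on a word in
$W$ replaces two consecutive letters $(r,s)$ by $(s,s^{-1}rs)$ or by
$(rsr^{-1},r)$. Subwords need not consist of consecutive letters.

Loops in the complement of a finite subset of $\BC$ are based at a large
positive real number, and $\gamma\gamma'$ means $\gamma$ followed by
$\gamma'$.

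\section{Well-generated groups}
\label{secgroups}

Theorems \ref{main} and \ref{garside} are compatible with products. We
therefore assume from now on that $W$ is irreducible, non-trivial and
well-generated, and we set $n:=\dim V$.

Let $f=(f_1,\dots,f_n):V\to\BC^n$ be a system of basic invariants, of
degrees $2\leq d_1\leq\dots\leq d_n=:h$. Let
$d_1^*\geq\dots\geq d_{n-1}^*>d_n^*=0$ be the codegrees. For each
reflecting hyperplane $H$, let $\lambda_H$ be a linear form with kernel
$H$, and $e_H$ the order of the group fixing $H$ pointwise. We use the
following classical facts (see \cite{lt}).
\begin{itemize}
\item[(F1)] The map $f$ is proper and identifies $W\backslash V$ with
$\BC^n$. The stabiliser of a vector is generated by reflections. We have
$\prod_H\lambda_H^{e_H}=\Delta\circ f$ for a square-free polynomial
$\Delta$, and $\sum_He_H=\sum_i(d_i+d_i^*)$.
\item[(F2)] For all $i$, $d_i+d_i^*=h$ (Orlik-Solomon, \cite{os80}).
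\item[(F3)] If an integer $d\geq1$ divides as many degrees as codegrees,
some element of $W$ has an eigenvector in $V^{\reg}$ for the eigenvalue
$\exp(2\I\pi/d)$ (Lehrer-Springer; see \cite{lm} for a case-free proof).
\end{itemize}
By (F1), $f$ restricts to an unramified Galois covering, with group $W$,
$$V^{\reg}\longrightarrow X:=\{p\in\BC^n\mid\Delta(p)\neq0\}.$$
Our goal is to show that $X$ is aspherical.

By (F2), we have $0<d_i,d_i^*<h$ for $i<n$, so (F3) applies to $d=h$. Set
$\zeta:=\exp(2\I\pi/h)$, and fix $c\in W$ and a unit vector
$\rho\in V^{\reg}$ with $c\rho=\zeta\rho$. For $i<n$, the equality
$f_i(\rho)=\zeta^{d_i}f_i(\rho)$ forces $f_i(\rho)=0$. After rescaling
$f_n$, we may assume that
$$f(\rho)=\be:=(0,\dots,0,1).$$

\begin{lemma}
\label{gap}
\begin{itemize}
\item[(i)] No element of $W$ has an eigenvalue $\exp(\I\theta)$ with
$0<\theta<2\pi/h$.
\item[(ii)] The element $c$ has no non-zero fixed vector, and $\zeta$ is
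a simple eigenvalue of $c$.
\item[(iii)] For $p\in\BC^n$, the polynomial $t\mapsto\Delta(p+t\be)$ has
degree $n$ and leading coefficient $\Delta(\be)$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Suppose that $gv=zv$ with $v\neq0$. Some $f_i(v)$ is non-zero, so
$z^{d_i}=1$, and $d_i\leq h$.

(ii) The differentials $df_i(\rho)$ form a basis of $V^*$, and
$df_i(\rho)\circ c=\zeta^{1-d_i}df_i(\rho)$. The eigenvalues of $c$ are
thus the $\zeta^{1-d_i}$, as in \cite{springer}. None is $1$, and only
the last is $\zeta$.

(iii) The polynomial $\Delta$ is weighted homogeneous of weight $nh$, its
last variable has weight $h$, and $\Delta(\be)\neq0$.
\end{proof}

\section{Lyashko-Looijenga coverings}
\label{secLL}

\begin{defi}
For $p\in\BC^n$, let $LL(p)$ be the multiset of the $n$ zeros of
$t\mapsto\Delta(p+t\be)$. We say that $p$ is \emph{generic} if these
zeros are distinct.
\end{defi}

Thus $p\in X$ if and only if $0\notin LL(p)$. Since $\Delta$ is
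square-free, the non-generic points lie in an algebraic hypersurface. The
generic points of any connected open set form a connected dense subset
of it.

Let $g$ be the local inverse of $f$ with $g(\be)=\rho$. For $|t|$ large,
set $s:=t^{-1/h}$, taking $s>0$ at the basepoint, and
\begin{equation}
\label{branch}
v_p(t):=s^{-1}g(s^{d_1}p_1,\dots,s^{d_{n-1}}p_{n-1},1+s^hp_n)
=t^{1/h}\rho+O(1).
\end{equation}
Then $f(v_p(t))=p+t\be$. Analytic continuation along a loop $\gamma$ in
$\BC-LL(p)$ turns $v_p$ into $m_p(\gamma)v_p$, for a unique
$m_p(\gamma)\in W$. The map $m_p$ is a group morphism. For a fixed
$\gamma$, the element $m_p(\gamma)$ is locally constant in $p$. By
\eqref{branch}, a large counterclockwise circle is sent to $c$.

\begin{lemma}[Rigidity]
\label{rigid}
Let $\sigma\subset\BC$ be a finite set containing $LL(p)$ and $LL(q)$. If
$m_p$ and $m_q$ agree on $\pi_1(\BC-\sigma)$, then $p=q$.
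\end{lemma}

\begin{proof}
Set $u:=v_p-v_q$. Continuation along $\gamma$ turns $u$ into
$m_p(\gamma)u$, so $\|u\|^2$ is a single-valued subharmonic function on
$\BC-\sigma$. It is bounded near $\sigma$ because $f$ is proper, and near
infinity by \eqref{branch}. By Liouville's theorem it is constant. Its
Laplacian is $4\|u'\|^2$, so $u$ is a constant vector. This vector is
fixed by $c$, hence zero. Applying $f$, we get $p=q$.
\end{proof}

\begin{coro}
\label{covering}
\begin{itemize}
\item[(i)] The map $LL$ is proper. It makes the set of generic points a
connected covering of the space of $n$-element subsets of $\BC$.
\item[(ii)] Suppose that $LL(p_k)$ converges to a multiset $\sigma$, and
that $m_{p_k}(\gamma)$ is eventually constant for each $\gamma$ in a
family of loops generating $\pi_1(\BC-\sigma)$. Then $p_k$ converges.
\end{itemize}
\end{coro}

\begin{proof}
If $LL(p)$ is supported at $0$, then $m_p$ and $m_0$ both send the
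generator of $\pi_1(\BC-\{0\})$ to $c$, so $p=0$. The lower coefficients
of $\Delta(p+t\be)$ are therefore weighted homogeneous polynomials in $p$
with no common zero except the origin. Hence $LL$ is proper. Near a
generic point, $LL$ is injective by rigidity, so it is a local
homeomorphism by invariance of domain. This proves (i). In (ii), the
sequence is bounded, and rigidity shows that it has only one cluster
point.
\end{proof}

Let $p\in X$ and $\vartheta\in[0,2\pi)$. Consider the loop which follows
a large circle from argument $0$ to argument $\vartheta$, runs
counterclockwise around a thin sector with apex $0$ containing the ray of
argument $\vartheta$, and comes back. Its image under $m_p$ is the
\emph{label of $p$ at $\vartheta$}. The label is $1$ if the ray misses
$LL(p)$. The product of the labels, taken by decreasing $\vartheta$, is
$c$.

Let $X_1$ be the set of $p$ such that $LL(p)$ lies on the unit circle.
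For a finite subset of the unit circle, the loops above generate the
fundamental group of the complement. By rigidity, \emph{a point of $X_1$
is determined by its labels on the open interval $(0,2\pi)$}.

Let $\theta=(\theta_1,\dots,\theta_n)$ with
$2\pi>\theta_1>\dots>\theta_n>0$. Each point $p$ with
$LL(p)=\{\exp(\I\theta_j)\}_j$ gives a word $\br=(r_1,\dots,r_n)$, where
$r_j$ is the label at $\theta_j$. By path lifting, the set of words
obtained does not depend on $\theta$.

\begin{defi}
We denote this set of words by $\CD$. For $\br\in\CD$, we write
$p(\br,\theta)$ for the corresponding point of $X_1$.
\end{defi}

By Corollary \ref{covering} (ii), the map $\theta\mapsto p(\br,\theta)$
extends continuously to the closed simplex
$2\pi\geq\theta_1\geq\dots\geq\theta_n\geq0$. The label of
$p(\br,\theta)$ at $\vartheta\in(0,2\pi)$ is then the ordered product of
the $r_j$ such that $\theta_j=\vartheta$.

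\begin{prop}
\label{hurwitz}
\begin{itemize}
\item[(i)] The set $\CD$ is a single orbit under Hurwitz moves.
\item[(ii)] The letters of a word in $\CD$ have product $c$. Each of them
is a reflection whose non-trivial eigenvalue is $\exp(2\I\pi/e)$, for
some integer $e\geq2$.
\item[(iii)] If $\br,\br'\in\CD$ satisfy $r_1\cdots r_k=r'_1\cdots r'_k$,
they are related by Hurwitz moves, each acting within the first $k$
letters or within the last $n-k$.
\end{itemize}
\end{prop}

\begin{proof}
A half-twist exchanging two neighbouring points acts on the loops, and
hence on the labels, by a Hurwitz move. So (i) follows from Corollary
\ref{covering} (i).

(ii) By connectedness, it is enough to find the monodromy around the
points of $LL(p)$ for one generic $p$. Choose $p$ so that the line
$p+\BC\be$ avoids the images of all intersections of two distinct
reflecting hyperplanes. As $t$ tends to $t_0\in LL(p)$, a branch $v(t)$
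tends to a point lying on exactly one hyperplane $H$. The local monodromy
fixes this point, so it fixes $H$ pointwise. Moreover
$\lambda_H(v(t))^{e_H}/(t-t_0)$ has a non-zero limit, so the monodromy
multiplies $\lambda_H$ by $\exp(2\I\pi/e_H)$.

(iii) Let $\theta^0$ have its first $k$ coordinates equal to $3\pi/2$ and
the others equal to $\pi/2$. The points $p(\br,\theta^0)$ and
$p(\br',\theta^0)$ have the same labels, so they are equal. Let $U$ be
the set of multisets with $k$ points in the open lower half-plane and
$n-k$ in the open upper half-plane. For $\theta$ in the open simplex and
close to $\theta^0$, the points $p(\br,\theta)$ and $p(\br',\theta)$ lie
in the same component of $LL^{-1}(U)$. They are joined in it by a path of
generic points. The image of this path is a product of half-twists
performed within the two half-planes.
\end{proof}

\section{A finite model for the discriminant complement}
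\label{secK}

Recall that the bar construction of $W$ has one simplex $[g_1|\dots|g_k]$
for each word in $W$. We use the coordinates
$2\pi\geq\theta_1\geq\dots\geq\theta_k\geq0$ on this simplex. A point
then defines a function $(0,2\pi)\to W$, sending $\vartheta$ to the
ordered product of the $g_j$ with $\theta_j=\vartheta$. Two points are
identified in the bar construction exactly when they define the same
function.

\begin{defi}
Let $K$ be the union, in the bar construction, of the closed simplices
$[r_1|\dots|r_n]$ for $\br\in\CD$.
\end{defi}

\begin{theo}
\label{model}
The space $X$ deformation retracts onto $X_1$, and $X_1$ is homeomorphic
to $K$.
\end{theo}

\begin{proof}
For $0\leq\tau\leq1$, set $\phi_\tau(z):=z|z|^{-\tau}$. When $\tau<1$,
this is a homeomorphism of $\BC$ preserving each ray. Let $X^{\gen}$ be
the set of generic points of $X$. Homotopy lifting provides maps
$\Phi_\tau:X^{\gen}\to X^{\gen}$, for $0\leq\tau<1$, such that $\Phi_0$
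is the identity and
$$LL(\Phi_\tau p)=\phi_\tau(LL(p)),\qquad
m_{\Phi_\tau p}(\phi_\tau\circ\gamma)=m_p(\gamma).$$

Suppose that $(p_k,\tau_k)\in X^{\gen}\times[0,1)$ converges to
$(p,\tau)\in X\times[0,1]$. Then $LL(\Phi_{\tau_k}p_k)$ converges to
$\sigma:=\phi_\tau(LL(p))$. If $\tau<1$, the monodromy of
$\Phi_{\tau_k}p_k$ along a loop $\gamma$ avoiding $\sigma$ is eventually
$m_p(\phi_\tau^{-1}\circ\gamma)$. If $\tau=1$, its monodromy around a
thin sector containing a point of $\sigma$ is eventually the
corresponding label of $p$. In both cases $\Phi_{\tau_k}p_k$ converges,
by Corollary \ref{covering} (ii).

Therefore $\Phi$ extends continuously to $X\times[0,1]$, and
$\Phi_1(X)\subseteq X_1$. For $p\in X_1$, the path
$\tau\mapsto\Phi_\tau p$ stays in one fibre of $LL$. This fibre is finite
by rigidity, so the path is constant. This proves the first assertion.

Since the points of $X_1$ are determined by their labels on $(0,2\pi)$,
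the maps $p(\br,\cdot)$ glue to a continuous injection $K\to X_1$. The
points $p\in X$ for which the elements of $LL(p)$ have distinct non-zero
arguments are dense in $X$, and $\Phi_1$ sends them into the image of
$K$. As $K$ is compact, its image is all of $\Phi_1(X)=X_1$, and the
injection is a homeomorphism.
\end{proof}

\section{Simple elements}
\label{secsimple}

\begin{defi}
An element $x\in W$ is \emph{simple} if it is the product of an initial
segment of a word in $\CD$. Such a segment is a \emph{decomposition} of
$x$. We write $w\preccurlyeq x$ if some decomposition of $x$ begins with
a decomposition of $w$. The set of simple elements is denoted by $S$, and
the letters of the words in $\CD$ are called \emph{atoms}.
\end{defi}

Let $M_x:=(1-x)V$ and $\rk x:=\dim M_x$. Define a linear form and a
sesquilinear form on $V$ by
$$\mu(\xi):=\langle\xi,\rho\rangle,\qquad
\chi(\xi,\eta):=\langle(1-c)^{-1}\xi,\eta\rangle.$$
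Since $c$ is unitary,
\begin{equation}
\label{symm}
\chi(\xi,\eta)+\overline{\chi(\eta,\xi)}=\langle\xi,\eta\rangle.
\end{equation}
Since $\rho\in V^{\reg}$, each atom $r$ has a unique root $\alpha_r$ with
$\mu(\alpha_r)=1$. Let $\epsilon_r$ be its non-trivial eigenvalue, and
set $b_r:=\|\alpha_r\|^2/(1-\epsilon_r)$, so that
$$r\xi=\xi-b_r^{-1}\langle\xi,\alpha_r\rangle\,\alpha_r.$$
The identity
\begin{equation}
\label{cot}
\frac{1}{1-\exp(\I\varphi)}=\frac12+\frac{\I}{2}\cot\frac{\varphi}{2}
\end{equation}
and Proposition \ref{hurwitz} (ii) show that $\re b_r>0$ and
$\im b_r\geq0$.

\begin{lemma}
\label{basic}
Let $(r_1,\dots,r_k)$ be a decomposition of $x$, with roots
$\alpha_1,\dots,\alpha_k$.
\begin{itemize}
\item[(i)] The $\alpha_i$ form a basis of $M_x$.
\item[(ii)] The decompositions of $x$ form a single Hurwitz orbit. Any
subword of one of them occurs at the beginning of another, and at the end
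of another.
\item[(iii)] We have $\chi(\alpha_i,\alpha_i)=b_{r_i}$, and
$\chi(\alpha_i,\alpha_j)=0$ for $i<j$.
\item[(iv)] A simple element $x$ is determined by $M_x$.
\end{itemize}
\end{lemma}

\begin{proof}
Extend the decomposition to $(r_1,\dots,r_n)\in\CD$. We always have
$M_{gg'}\subseteq M_g+M_{g'}$, and $M_c=V$. This gives (i). The first
half of (ii) is Proposition \ref{hurwitz} (iii). The second half holds
because Hurwitz moves can carry any letter past any other, unchanged.

(iii) Carrying $r_i$ to the front does not affect the later letters, so
we may assume that $i=1$. Let $v\neq0$ be orthogonal to
$\alpha_2,\dots,\alpha_n$, and scale it so that
$\langle v,\alpha_1\rangle=b_{r_1}$. Then $(1-c)v=(1-r_1)v=\alpha_1$, so
$\chi(\alpha_1,\cdot)=\langle v,\cdot\rangle$.

(iv) Set $x':=x^{-1}c$. By (i) and (iii),
$M_{x'}=\{\eta\mid\chi(M_x,\eta)=0\}$, so $M_x$ determines $M_{x'}$. The
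element $x$ is the identity on $M_x^\perp$ and agrees with $c$ on
$M_{x'}^\perp$. These two subspaces span $V$.
\end{proof}

By (ii), $\preccurlyeq$ is a partial order on $S$, and the atoms
$r\preccurlyeq x$ are the letters of the decompositions of $x$. We write
$x=w_1\cdot\ldots\cdot w_m$, and speak of a \emph{factorisation}, if
concatenating decompositions of the $w_j$ gives a decomposition of $x$.
By (ii) again, the choice of these decompositions is immaterial.

Two simple elements $w,w'$ are \emph{orthogonal} if $M_w\perp M_{w'}$.
Consecutive orthogonal factors of a factorisation may be exchanged. On
the other hand, (iii) and \eqref{symm} show that two non-orthogonal
factors can occur in only one order.

The \emph{graph} of a decomposition has the letters as vertices, with an
edge between any two that are not orthogonal. If it is disconnected, the
decomposition is a shuffle of decompositions of two orthogonal elements
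$y,y'\neq1$. Hurwitz moves preserve this property, so every decomposition
of $x=y\cdot y'$ is then such a shuffle.

\begin{defi}
A simple element $x\neq1$ is \emph{irreducible} if one of its
decompositions, hence each of them, has a connected graph. A \emph{cut}
of an irreducible $x$ is a factorisation $x=w\cdot w'$ with $w$ and $w'$
irreducible. To a cut we attach the real linear form on $M_x$ given by
$$\ell_{w,w'}(\xi+\xi'):=\im\mu(\xi')\qquad(\xi\in M_w,\ \xi'\in M_{w'}).$$
\end{defi}

\section{An inequality between roots}

\begin{prop}
\label{ineq}
Let $r$ and $s$ be distinct atoms with $\chi(\alpha_r,\alpha_s)\neq0$.
Then
$$\im\chi(\alpha_r,\alpha_s)>\max(\im b_r,\im b_s).$$
\end{prop}

\begin{proof}
Write $\alpha:=\alpha_r$ and $\beta:=\alpha_s$. For
$0\leq\theta<2\pi/h$, set $z:=\exp(\I\theta)$ and
$$\chi_\theta(\xi,\eta):=\langle(1-z^{-1}c)^{-1}\xi,\eta\rangle.$$
This form also satisfies \eqref{symm}. Let $(g_1,g_2;b_1,b_2)$ be either
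$(r^{-1},s;\overline{b_r},b_s)$ or $(r,s^{-1};b_r,\overline{b_s})$, and
consider the matrix
$$N_\theta:=\begin{pmatrix}
\chi_\theta(\alpha,\alpha)-b_1&-\overline{\chi_\theta(\alpha,\beta)}\\
\chi_\theta(\alpha,\beta)&\chi_\theta(\beta,\beta)-b_2
\end{pmatrix}.$$
Its diagonal entries are purely imaginary, say $\I\,P_\theta$ and
$\I\,Q_\theta$. Thus
$\det N_\theta=|\chi_\theta(\alpha,\beta)|^2-P_\theta Q_\theta$ is real.
According to our choice, $(P_0,Q_0)$ is $(2\im b_r,0)$ or $(0,2\im b_s)$.
In particular $\det N_0>0$.

Suppose that $N_\theta$ kills a non-zero column vector $(a,a')$. Set
$\xi:=(1-z^{-1}c)^{-1}(a\alpha+a'\beta)$, which is not zero. The second
row says that $g_2\xi=\xi-a'\beta$. The first row then says that
$$g_1g_2\xi=\xi-a\alpha-a'\beta=z^{-1}c\xi.$$
So $z$ is an eigenvalue of $(g_1g_2)^{-1}c\in W$, which Lemma \ref{gap}
(i) forbids for $\theta>0$. We conclude that $\det N_\theta>0$ on the
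whole interval.

Now let $\theta$ tend to $2\pi/h$. Diagonalising $c$ and using
\eqref{cot}, we may write
$$\chi_\theta(\xi,\eta)=\chi(\xi,\eta)
+\I\,\bigl(\kappa_\theta\,\mu(\xi)\overline{\mu(\eta)}
+T_\theta(\xi,\eta)\bigr),$$
where $\kappa_\theta$ is real and $T_\theta$ is a Hermitian form with
$\rho$ in its kernel. The eigenvalues of $c$ on $\rho^\perp$ have
arguments in $(2\pi/h,2\pi)$, and the cotangent is decreasing. Hence
$\kappa_\theta\to+\infty$, while $T_\theta$ tends to a form $T$ which is
positive definite on $\rho^\perp$. As $\mu(\alpha)=\mu(\beta)=1$, the
terms in $\kappa_\theta^2$ cancel in the determinant, and
$$\det N_\theta=\kappa_\theta\bigl(2\im\chi(\alpha,\beta)-P_0-Q_0
-T_\theta(\alpha-\beta,\alpha-\beta)\bigr)+O(1).$$
The vector $\alpha-\beta$ is a non-zero element of $\rho^\perp$.
Therefore
$$2\im\chi(\alpha,\beta)\geq P_0+Q_0+T(\alpha-\beta,\alpha-\beta)
>P_0+Q_0.$$
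The two choices of $(g_1,g_2)$ give the two required inequalities.
\end{proof}

We shall use the proposition only through the following corollary.

\begin{coro}
\label{local}
Let $x$ be irreducible, of rank at least $2$.
\begin{itemize}
\item[(i)] If $x=r\cdot u=u\cdot r'$ are two cuts, where $r$ and $r'$ are
atoms, then $\ell_{r,u}(\alpha_{r'})>0$ and $\ell_{u,r'}(\alpha_r)>0$.
\item[(ii)] If $\rk x=2$ and $x=r\cdot r'$, then
$\ell_{r,r'}(\alpha_t)>0$ for every atom $t\preccurlyeq x$ other than $r$
and $r'$.
\end{itemize}
\end{coro}

\begin{proof}
(i) We have $r'=u^{-1}ru$, so $\alpha_{r'}=\tau u^{-1}\alpha_r$ for some
$\tau\neq0$. Hence $\alpha_{r'}\in\tau\alpha_r+M_u$ and
$b_{r'}=|\tau|^2b_r$. If $r'=r$, then $\tau=1$, so $u$ fixes $\alpha_r$
and is orthogonal to $r$. This is excluded, since $x$ is irreducible.
By Lemma \ref{basic} (iii),
$\chi(\alpha_r,\alpha_{r'})=\overline{\tau}b_r$, and the proposition
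gives
$$\re\tau\,\im b_r-\im\tau\,\re b_r>\max(1,|\tau|^2)\im b_r
\geq\re\tau\,\im b_r.$$
So $\im\tau<0$. It remains to note that
$\ell_{r,u}(\alpha_{r'})=\im(1-\tau)$ and
$\ell_{u,r'}(\alpha_r)=\im\tau^{-1}$.

(ii) Write $\alpha_t=\tau\alpha_r+(1-\tau)\alpha_{r'}$, with
$\tau\neq0,1$. Then $\chi(\alpha_r,\alpha_t)=\overline{\tau}b_r$ and
$\chi(\alpha_t,\alpha_{r'})=(1-\tau)b_{r'}$. The proposition gives
$$(\re\tau-1)\im b_r>\im\tau\,\re b_r,\qquad
-\re\tau\,\im b_{r'}>\im\tau\,\re b_{r'}.$$
If $\im\tau\geq0$, these imply both $\re\tau>1$ and $\re\tau<0$. So
$\ell_{r,r'}(\alpha_t)=-\im\tau>0$.
\end{proof}

\section{Locally convex complexes}

This section does not involve reflection groups. Fix a real affine space
of dimension $D\geq3$.

\begin{defi}
A \emph{locally convex complex} is a finite family of convex polytopes of
dimension $D-1$, called \emph{cells}, with the following data. Each cell
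$F$ carries an affine function $\ell_F$ vanishing on it. Across each
facet $R$ of a cell $F$ there is a \emph{neighbour} $F'$, which is a cell
having $R$ as a facet and $F$ as its neighbour across $R$. We call $R$ a
\emph{ridge}, and we require:
\begin{itemize}
\item[(C1)] $\ell_F>0$ on $F'-R$;
\item[(C2)] if one turns around a $(D-3)$-dimensional face of a cell, by
crossing successively the ridges which contain it, one is back after at
most four steps.
\end{itemize}
The complex is \emph{connected} if any two cells are joined by a chain of
neighbours.
\end{defi}

\begin{prop}
\label{localglobal}
The cells of a non-empty connected locally convex complex are the facets
of a convex polytope, each taken once, and all the $\ell_F$ are
non-negative on this polytope.
\end{prop}

\begin{proof}
It is enough to prove that each $\ell_F$ is non-negative on all cells.
Indeed, let $Q$ be the convex hull of the cells. A cell $F$ then lies in
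the facet $Q\cap\{\ell_F=0\}$. By (C1), the functions attached to its
neighbours show that the boundary of $F$ lies in the boundary of that
facet. So $F$ is a facet of $Q$, and the adjacency graph of the cells is
a connected covering of the adjacency graph of the facets. The cycles
around the $(D-3)$-faces of $Q$ have length at least $3$, so by (C2) they
lift to closed cycles. Since $\partial Q$ is simply connected, the
covering is trivial.

We now argue by induction on $D$.

\emph{The case $D=3$.} Glue the polygons into a closed connected surface.
Each vertex lies on three or four edges, and by (C1) these are the edges
of a convex cone. Let $\lambda$ be an affine function which is
non-constant on every edge. At each vertex, the edges along which
$\lambda$ decreases are consecutive in the cyclic order. Two consecutive
descending edges bound a polygon with this vertex at the top, so their
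lower ends are joined by a path through lower vertices. It follows that
the edge graph stays connected when the vertices are deleted one at a
time, from the top down. So a vertex with no descending edge is a lowest
vertex. If $\lambda$ is close to $\ell_F$, the lowest vertex of $F$ has
no descending edge. Letting $\lambda$ tend to $\ell_F$, we get
$\ell_F\geq0$ at all vertices.

\emph{The case $D\geq4$.} Call a hyperplane $H$ \emph{generic} if it
contains no vertex of any cell. The non-empty sections $F\cap H$ then
form a locally convex complex in $H$, and the induction hypothesis
applies to each of its connected components. Fix a cell $F_0$. Say that
$H$ \emph{reaches} $F$ if $H$ is generic, and $F_0\cap H$ and $F\cap H$
belong to the same component. In that case $\ell_{F_0}\geq0$ on
$F\cap H$.

We claim that if some $H$ reaches $F$, and $y\in F$ is not a vertex of
any cell, then some hyperplane through $y$ reaches $F$. We may assume
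that $y\notin H$ and $F\neq F_0$. Let $Q\subset H$ be the polytope
bounded by the component of $F_0\cap H$. Choose a hyperplane $L$ of $H$
which meets $F_0$ and $F$ and contains no vertex of $Q$. The polytope
$Q\cap L$ has dimension $D-2\geq2$, so its facets are connected by
adjacency. This gives a chain of neighbours from $F_0$ to $F$, in which
each ridge crossed has points of $H$ strictly on both sides of $L$. The
hyperplane spanned by $L$ and $y$ thus cuts through all these ridges. So
does any nearby generic hyperplane through $y$, which proves the claim.

The claim shows that $\ell_{F_0}\geq0$ on every cell that can be reached.
Taking $y$ in a ridge, it also shows that the neighbours of such a cell
can be reached. By connectedness, every cell can be reached.
\end{proof}

\section{The root cone}
\label{seccone}

\begin{defi}
For $x\in S$, let $C_x$ be the real convex cone generated by the roots
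$\alpha_r$ of the atoms $r\preccurlyeq x$.
\end{defi}

This cone spans $M_x$ over $\BC$ and lies in $\{\im\mu=0\}$. It is the
cone over the polytope $C_x\cap\{\mu=1\}$. If $x=y\cdot y'$ with $y$ and
$y'$ orthogonal, then $C_x=C_y+C_{y'}$.

\begin{theo}
\label{cone}
Let $x$ be irreducible of rank $k$. Then $C_x$ has dimension $2k-1$. If
$k\geq2$, its facets are the cones $C_w+C_{w'}$, where $x=w\cdot w'$ runs
over the cuts of $x$. The form $\ell_{w,w'}$ vanishes on the
corresponding facet and is positive on the rest of $C_x$.
\end{theo}

The proof needs two pieces of bookkeeping.

\subsection*{Configurations}
A \emph{configuration} is a set $G$ of irreducible elements, its
\emph{blocks}, which in some order form a factorisation of a simple
element $y$. We call $y$ the \emph{product} of $G$, and we set
$C_G:=\sum_{w\in G}C_w$. This sum is direct.

The relative order of two non-orthogonal blocks is forced, and the
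admissible orders are the linear extensions of the partial order
generated by these constraints. Two blocks form a \emph{covering pair} if
they are not orthogonal and are consecutive in some admissible order. A
covering pair may be \emph{merged} into a single irreducible block. The
covering pairs are the edges of the Hasse diagram. They form a graph
without triangles, which is connected if $y$ is irreducible. In that
case, there are exactly two covering pairs when $|G|=3$, and at most four
when $|G|=4$.

\begin{lemma}
\label{config}
Consider only configurations for whose blocks Theorem \ref{cone} holds.
\begin{itemize}
\item[(i)] If $G$ has product $y$, then $\dim C_G=2\rk y-|G|$. The facets
of $C_G$ are the cones $C_{G'}$, where $G'$ is obtained by replacing a
block with the two factors of one of its cuts, or by deleting a block of
rank $1$.
\item[(ii)] The cone $C_G$ determines $G$.
\end{itemize}
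\end{lemma}

\begin{proof}
Statement (i) holds because the sum is direct. For (ii), suppose that
$C_G=C_{G'}$ and let $w\in G$. Each extreme ray of $C_w$ is an extreme
ray of $C_{G'}$, so $C_w$ is the sum of the cones $C_w\cap M_{w'}$, for
$w'\in G'$. Each non-zero summand lies in $\{\im\mu=0\}$, and so has
dimension at most $2\dim_{\BC}(M_w\cap M_{w'})-1$. Since
$\dim C_w=2\rk w-1$, there is only one such summand. Thus $M_w$ is
contained in some $M_{w'}$. By symmetry $M_w=M_{w'}$, and $w=w'$ by Lemma
\ref{basic} (iv).
\end{proof}

\subsection*{The cuts of a decomposition}
Let $\br=(r_1,\dots,r_k)$ be a decomposition of an irreducible $x$, with
$k\geq2$. A \emph{cut of $\br$} is a cut of $x$ obtained by repeatedly
exchanging consecutive orthogonal letters of $\br$ and then splitting the
word in two. Every cut of $x$ is a cut of some decomposition. Set
$$O_{\br}:=\{a\in\BR^k\mid a_i\leq a_j\text{ whenever $i<j$ and
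$r_i,r_j$ are not orthogonal}\}.$$
Modulo the constant vectors, this is a pointed cone of dimension $k-1$.

A face of $O_{\br}$ is obtained by turning some of the inequalities into
equalities. The level sets of a generic point of a face of dimension
$m-1$ are therefore $m$ connected subsets of the graph of $\br$. Sorting
the letters by level gives a factorisation of $x$ into $m$ irreducible
factors. In particular, the extreme rays of $O_{\br}$ correspond to the
cuts of $\br$, each ray being spanned by the indicator function of the
second factor. If two extreme rays span a $2$-dimensional face, their
cuts are obtained by merging covering pairs in one configuration with
three blocks.

\begin{proof}[Proof of Theorem \ref{cone}]
We use induction on $k$. The case $k=1$ is clear.

Suppose that $k=2$. Then $x$ has at least three atoms, and Corollary
\ref{local} (ii) shows that $C_x\cap\{\mu=1\}$ is a polygon with an edge
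$[\alpha_r,\alpha_{r'}]$ for each decomposition $(r,r')$. Every atom is
the first letter of one decomposition and the last letter of another.
This gives two distinct edges at each vertex, so there are no other
edges.

Suppose that $k\geq3$. We work in the affine space $M_x\cap\{\mu=1\}$, of
real dimension $D=2k-2$, and we identify cones with their traces on it.
As cells we take the $C_w+C_{w'}$, for the cuts $x=w\cdot w'$, with the
functions $\ell_{w,w'}$. They have dimension $D-1$. We check that they
form a connected locally convex complex.

\emph{Step 1: ridges and condition {\rm(C1)}.} By Lemma \ref{config}, a
facet of a cell is a cone $R=C_G$ of one of two kinds.

In the first kind, $G=\{u\}$ with $\rk u=k-1$. The cells having $R$ as a
facet are those of the two cuts $x=r\cdot u=u\cdot r'$. Condition (C1) is
Corollary \ref{local} (i).

In the second kind, $G$ has three blocks and product $x$. The cells
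having $R$ as a facet are the two obtained by merging a covering pair.
Call them $F$ and $F'$. Say that $F'$ merges $w_1\cdot w_2$, and let
$w_3$ be the remaining block, which may come before or after them. Write
$\xi\in F'-R$ as $\xi_1+\xi_2+\xi_3$, with $\xi_i\in M_{w_i}$. Then
$\im\mu(\xi_3)=0$, and $\im\mu(\xi_2)>0$ by the induction hypothesis for
$w_1w_2$. The cut of $F$ has $w_1$ in its first factor and $w_2$ in its
second. Hence $\ell_F(\xi)=\im\mu(\xi_2)>0$.

\emph{Step 2: condition {\rm(C2)}.} Let $C_G$ be a $(D-3)$-dimensional
face of a cell. It is enough to show that it is a facet of at most four
ridges. Such a ridge arises from $G$ by merging a covering pair or by
adding a block of rank $1$. Again there are two possibilities.

If $G$ has four blocks and product $x$, no block can be added, and there
are at most four covering pairs.

Otherwise $G=\{w_1,w_2\}$, and its product has rank $k-1$. An added atom
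completes a factorisation of $x$, so it is determined by its position
relative to $w_1$ and $w_2$. If $w_1$ and $w_2$ are not orthogonal, there
are three positions and one merge. If they are orthogonal, there is no
merge and there are four positions: before both, after both, or between
them in either order.

\emph{Step 3: connectedness.} The extreme rays of a pointed polyhedral
cone are connected through its $2$-dimensional faces. So all the cuts of
a given decomposition $\br$ lie in one component of the complex. We show
that a Hurwitz move on $(r_j,r_{j+1})$ does not change this component. If
the two letters are orthogonal, the move does not change the set of cuts.
If not, the equation $a_j=a_{j+1}$ defines a face of $O_{\br}$, which is
non-zero because $k\geq3$. An extreme ray of this face is a cut with
$r_j$ and $r_{j+1}$ in the same factor, and it remains a cut after the
move. Connectedness now follows from Lemma \ref{basic} (ii).

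By Proposition \ref{localglobal}, the cells are the facets of their
convex hull, on which the $\ell_{w,w'}$ are non-negative. Every atom of
$x$ is a letter of some decomposition, so its root lies in a cell. The
convex hull is therefore $C_x\cap\{\mu=1\}$.
\end{proof}

\section{The lattice property}
\label{seclattice}

\begin{lemma}
\label{face}
If $w\preccurlyeq x$, then $C_x\cap M_w=C_w$, and this cone is a face of
$C_x$.
\end{lemma}

\begin{proof}
We use induction on $\rk x$, and we may assume that $w\neq1,x$. Choose a
decomposition $\br$ of $x$ which begins with a decomposition of $w$. We
first find a factorisation $x=y\cdot y'$, where $y,y'\neq1$ are the
products of complementary subwords of $\br$, such that $C_y+C_{y'}$ is a
face of $C_x$ containing $C_x\cap M_w$.

If $x$ is not irreducible, take $y$ and $y'$ orthogonal, so that
$C_y+C_{y'}=C_x$. If $x$ is irreducible, consider for $a\in\BR^k$ the
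form
$$\ell_a\Bigl(\sum_jz_j\alpha_{r_j}\Bigr):=\sum_ja_j\im z_j.$$
It vanishes on $C_x$ when $a$ is constant. Let $a$ be the indicator
function of the letters coming after $w$. Then $a\in O_{\br}$, so on
$C_x$ the form $\ell_a$ is a positive combination of the forms
$\ell_{y,y'}$ attached to some cuts of $\br$. These forms are
non-negative on $C_x$, and $\ell_a$ vanishes on $M_w$. So each of them
vanishes on $C_x\cap M_w$, and any one of these cuts will do.

The letters of $w$ are shared between $y$ and $y'$. They give elements
$w_1\preccurlyeq y$ and $w_2\preccurlyeq y'$ with
$M_w=M_{w_1}\oplus M_{w_2}$ and $w_1,w_2\preccurlyeq w$. By induction,
$$C_x\cap M_w=(C_y\cap M_{w_1})+(C_{y'}\cap M_{w_2})=C_{w_1}+C_{w_2},$$
and this is a face of $C_y+C_{y'}$. We conclude with the inclusions
$C_{w_1}+C_{w_2}\subseteq C_w\subseteq C_x\cap M_w$.
\end{proof}

\begin{lemma}
\label{inclusion}
For $x,y\in S$, we have $y\preccurlyeq x$ if and only if
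$M_y\subseteq M_x$.
\end{lemma}

\begin{proof}
One implication is clear. For the other, let first $y=r$ be an atom. By
Lemma \ref{face}, $C_r$ is an extreme ray of $C_c$, and it lies in
$C_c\cap M_x=C_x$. So it is one of the rays generating $C_x$, which means
that $r\preccurlyeq x$.

In general, write $y=r\cdot y'$ with $r$ an atom. By the first case,
$x=r\cdot x'$. Lemma \ref{basic} shows that $M_{y'}$ and $M_{x'}$ are the
intersections of $M_y$ and $M_x$ with the kernel of
$\chi(\alpha_r,\cdot)$. By induction on the rank, $y'\preccurlyeq x'$,
and hence $y\preccurlyeq x$.
\end{proof}

\begin{theo}
\label{lattice}
The poset $(S,\preccurlyeq)$ is a lattice.
\end{theo}

\begin{proof}
The cone $C_c$ is the cone of a configuration, formed by the orthogonal
irreducible factors of $c$. By Lemma \ref{config} (i), every face of
$C_c$ is also the cone of a configuration. Its complex span is therefore
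$M_y$, for some simple $y$.

Let $x,x'\in S$, and apply this to the face $C_x\cap C_{x'}$. We have
$M_y\subseteq M_x\cap M_{x'}$, so $y\preccurlyeq x,x'$. If
$y'\preccurlyeq x,x'$, then $C_{y'}\subseteq C_x\cap C_{x'}$, so
$M_{y'}\subseteq M_y$ and $y'\preccurlyeq y$. Thus $y$ is the meet of $x$
and $x'$. A finite poset with meets and a greatest element is a lattice.
\end{proof}

It remains to invoke a general result. Let $\Gamma$ be a finite group
generated by a set $A$, and let $l(g)$ be the least length of a positive
word in $A$ representing $g$. When $l(gg')=l(g)+l(g')$, we call $g$ a
\emph{left divisor} and $g'$ a \emph{right divisor} of $gg'$.

\begin{theo}[{\cite[Theorem 0.5.2]{dual}, \cite[Section 3]{cmw}}]
\label{cmw}
Let $c\in\Gamma$. Suppose that the left divisors and the right divisors
of $c$ form the same set $P$, that $A\subseteq P$, and that $P$ is a
lattice for both divisibility orders. Consider the subcomplex of the bar
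construction formed by the simplices $[g_1|\dots|g_k]$ such that
$g_1\cdots g_k\in P$ and $\sum_il(g_i)=l(g_1\cdots g_k)$. This complex is
aspherical, and its fundamental group is a Garside group.
\end{theo}

\begin{proof}[Proof of Theorems \ref{main} and \ref{garside}]
Let $A$ be the set of atoms, and $\Gamma$ the subgroup of $W$ which it
generates. For $x\in S$, Lemma \ref{basic} (i) gives $l(x)=\rk x$.

Every shortest word $(r_1,\dots,r_k)$ for $x$ is a decomposition of $x$.
Indeed, the span of its $k$ roots contains $M_x$, so it equals $M_x$. By
Lemma \ref{inclusion}, $x=r_1\cdot x'$ for some simple $x'$, and we
conclude by induction on $k$.

By Lemma \ref{basic} (ii), the left divisors of $x$ and its right
divisors are therefore both given by the condition $w\preccurlyeq x$. So
$P=S$, and both divisibility orders coincide with $\preccurlyeq$. By
Theorem \ref{lattice}, Theorem \ref{cmw} applies. The shortest words for
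$c$ are those in $\CD$, so the complex of that theorem is $K$.

By Theorem \ref{model}, $X=W\backslash V^{\reg}$ is aspherical and its
fundamental group is a Garside group. Finally, $V^{\reg}$ is a connected
covering of $X$, so its universal cover is contractible.
\end{proof}

\end{document}
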